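\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[BRK-type sets with tangencies of arbitrary order]{Sharp area bounds for BRK-type sets with tangencies of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\ge1$, we show that the least area of the $\delta$-neighbourhood of a Besicovitch--Rado--Kinney (BRK) type set, built from a nondegenerate smooth family of plane curves with $d$ free parameters, is comparable to $|\log\delta|^{-d}$. The associated maximal operator has $L^p$ norm comparable to $|\log\delta|^{d/p}$ for all $p\ge d+1$, which replaces the factor $\delta^{-\eps}$ in a theorem of Zahl by the optimal one. The main step is an entropy inequality for tangent curves. It also lowers the exponent in Zahl's bound for tangency rectangles from $1+\frac1d$ to the sharp value $1+\frac2{d(d+1)}$.
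\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The aim of this article is to prove the following theorem, along with the maximal inequality and the tangency bound behind it.

\begin{thm}\label{thm:area}
Let $d\ge1$, and let $\Gamma_{a,b}$, $a\in[1,2]$, $b\in B\subseteq\R^d$, be a nondegenerate family of smooth plane curves (Definition \ref{def:family}). If $E\subseteq\R^2$ contains one of the curves $\Gamma_{a,b}$ for every $a$, then its $\delta$-neighbourhood satisfies
\[
|E(\delta)|\ge c|\log\delta|^{-d},\qquad \delta\in(0,1/2).
\]
Some compact set $E$ of this kind satisfies $|E(\delta)|\le C|\log\delta|^{-d}$ for all $\delta\in(0,1/2)$.
\end{thm}

Thus each free parameter saves exactly one logarithm. For general families with $d\ge2$, the best earlier lower bound that we know of is $c_\eps\delta^\eps$.

The construction is an iteration of Perron type. The lower bound follows from an endpoint maximal inequality, Theorem \ref{thm:max}. C\'ordoba's $L^2$ argument handles the pairs of curves that cross at a large enough angle. For the other pairs we need a power saving over the known tangency bounds, and we obtain the optimal one at every order; see Theorem \ref{thm:rect}.

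\subsection{Background}
\subsubsection{Volume bounds}
Besicovitch and Rado \cite{BR} and Kinney \cite{Kin} found null sets in the plane that contain a circle of every radius. The quantitative problem is to decide how fast $|E(\delta)|$ can decay for sets of this type. For line segments in the plane, where $d=1$, the answer is $|\log\delta|^{-1}$ \cite{Cor,Kei}. Kolasa and Wolff \cite{KW} proved the same lower bound for spheres in $\R^n$, $n\ge3$. Chen and Yang \cite{CY} showed that it is attained, and extended both directions to many surfaces of revolution. Following them, we speak of \emph{compression} for constructions and \emph{anti-compression} for lower bounds.

These lower bounds all come from an $L^2$ estimate, which fails for plane curves that can be tangent. The planar problem is singled out in \cite{CY} as the hardest case. For circles and parabolas, where $d=2$, there are sets with $|E(\delta)|\lesssim|\log\delta|^{-2}$ \cite{YZ,CYZ}, while Wolff's theorem \cite{W97} gives $c_\eps\delta^\eps$ from below. Zahl \cite{Z} extended Wolff's theorem to all $d$.

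Two recent developments concern particular families. The local smoothing estimate with logarithmic loss in \cite{OAI} (see \cite{Wang}) gives, through Bernstein's inequality, a lower bound $|\log\delta|^{-C}$ for circles with some $C>2$. Polynomial graphs can be lifted to lines \cite{Nad,Lou}, so Kakeya estimates in $\R^{d+1}$ apply to them. We use neither fact.

\subsubsection{Tangency bounds}
Zahl's theorem rests on a count of tangency rectangles with exponent $1+\frac1d$, proved by polynomial partitioning. For $d=2$ the exponent $\frac32$ was obtained earlier by Wolff \cite{W00} for circles and by Pramanik, Yang and Zahl \cite{PYZ} for $C^2$ curves. Zahl leaves open whether $1+\frac1d$ is sharp. Maldague and Ortiz \cite{MO} reached $\frac43$ for well-spaced circles; see also \cite{Cut} for progress on the related problem of cutting circles into pseudo-segments.

\subsubsection{Sources of the method}
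Our proof uses entropy, and no polynomial partitioning or Fourier analysis. The bookkeeping adapts local entropy averages \cite{HS}, branching functions \cite{KS} and the calculus of coarse dimension \cite{Hru}. We freeze the highest derivative much as Guth freezes directions in \cite{Guth}. The new ingredient is an induction that alternates between tangency bounds and projection estimates of Kaufman type \cite{Kau}.

\subsection{Families with $d$ free parameters}
Let $B\subseteq\R^d$ be a closed ball, and let $\gamma(a,b,t)$ be smooth near $[1,2]\times B\times[0,1]$. Write $\Gamma_{a,b}$ for the graph of $\gamma_{a,b}=\gamma(a,b,\cdot)$ over $[0,1]$.

\begin{defn}[Nondegenerate family]\label{def:family}
The family $\Gamma_{a,b}$ is nondegenerate if the following hold at every point.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item (Cinematic curvature) $\det\partial_{(a,b)}(\gamma,\partial_t\gamma,\dots,\partial_t^d\gamma)\ne0$.
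\item (Free parameters) $\det\partial_b(\gamma,\partial_t\gamma,\dots,\partial_t^{d-1}\gamma)\ne0$.
\end{enumerate}
\end{defn}

Condition (a) is the one in \cite{Z}. Anti-compression uses only (a), and compression uses only (b).

\begin{rmk}
The model case is $\gamma=at^d+b_{d-1}t^{d-1}+\dots+b_0$. Arcs of circles of radius $a$ give $d=2$. Arcs of ellipses of area $a$ give $d=4$; here (b) holds because the affine curvature $(\pi/a)^{2/3}$ is a nonconstant affine function of $\partial_t^4\gamma$ once the lower derivatives are fixed.
\end{rmk}

\begin{rmk}
Revolving the curves about the line $t=-1$ produces, in every $\R^n$, surfaces of revolution for which the sharp volume bound is $|\log\delta|^{-d}$. To see this, apply Theorem \ref{thm:area} in each meridian half-plane.
\end{rmk}

\subsection{The maximal function}
For a function $f$ on $[0,1]$, let $f^\delta=\{(t,y):t\in[0,1],\ |y-f(t)|\le\delta\}$. Define
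\[
M_\delta F(a)=\sup_{b\in B}\frac1{2\delta}\int_{\gamma_{a,b}^\delta}|F|.
\]

\begin{thm}[Sharp maximal inequality]\label{thm:max}
For a nondegenerate family, $p\ge d+1$, $1\le q\le p$ and $\delta\in(0,1/2)$, we have
\[
\|M_\delta\|_{L^p(\R^2)\to L^q([1,2])}\sim|\log\delta|^{d/p}.
\]
\end{thm}

\subsection{Tangency rectangles}
A \emph{$(\delta,d)$-rectangle} is a set
\[
R=\{(t,y):t_R\le t\le t_R+\delta^{1/d},\ |y-p(t)|\le\delta\}\subseteq[0,1]\times\R,
\]
where $p$ is a polynomial of degree less than $d$. A function is \emph{tangent} to $R$ if its graph over $[t_R,t_R+\delta^{1/d}]$ lies in $R$. Two rectangles are \emph{essentially distinct} if $|R\cap R'|\le|R|/2$.

\begin{thm}[Sharp tangency bound]\label{thm:rect}
For $d\ge1$ and $\eps>0$ there is $\eta>0$ such that the following holds for $0<\delta<\eta$. Let $\cF$ be a finite set of functions with $C^{d+1}$ norm at most $\delta^{-\eta}$, and let $\cR$ be a set of essentially distinct $(\delta,d)$-rectangles. Suppose that for each $R\in\cR$ there is a set $\cF(R)\subseteq\cF$ of at least $\mu\ge1$ functions tangent to $R$, with
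\begin{equation}\label{eq:broad}
\#\{f\in\cF(R):|f^{(d)}(t_R)-y|\le\delta^\eta\}\le\eta\,\#\cF(R)\qquad\text{for all }y\in\R.
\end{equation}
Then
\[
\#\cR\le\delta^{-\eps}\Big(\frac{\#\cF}{\mu}\Big)^{1+\frac2{d(d+1)}}.
\]
The exponent cannot be lowered for any $d$.
\end{thm}

Condition \eqref{eq:broad} plays the role of Zahl's broadness hypothesis. It requires many curves in each rectangle, and we claim nothing about rectangles that are tangent to only two.

\subsection{Notation}
\begin{itemize}[leftmargin=*]
\item Constants implicit in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $d$ and on the family. For the families of Definition \ref{def:cin} they depend only on the order and on $A$.
\item Curves are functions on $[0,1]$, and $\|u\|_{C^k}=\max_{i\le k}\sup|u^{(i)}|$.
\item We put $Q_d=1+d(d+1)/2$. Thus $Q_d=Q_{d-1}+d=1+d+\binom d2$.
\end{itemize}

\section{Entropy of random curves}\label{sec:entropy}

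\subsection{Flat variables}
Fix a sequence of scales $r\to0$. All other objects may depend on the index of the sequence, which we suppress.

\smallskip
\fbox{Notation} We write $X\lessapprox Y$ if $X\le r^{-o(1)}Y$ uniformly on the sample space. Powers of $r$ that serve as lengths of intervals are rounded to powers of $2$.
\smallskip

A \emph{variable} is a sequence of random variables that take $r^{-O(1)}$ values. A variable $X$ is \emph{flat}, with entropy $h(X)$, if it takes $\lessapprox r^{-h(X)}$ values and each has probability $\lessapprox r^{h(X)}$. To \emph{refine} is to pass to a subsequence and condition on events of probability $\gtrapprox1$. A flat variable stays flat under refinement, with the same entropy.

For flat $X$, the number $h(X)$ is the limit of the Shannon entropy divided by $\log(1/r)$. Hence $h(X\mid Y):=h(X,Y)-h(Y)$ obeys the chain rule and decreases under further conditioning. We say that $X$ \emph{determines} $Y$ if $Y$ takes $\lessapprox1$ values on each level set of $X$; then $h(Y\mid X)=0$. Two variables are \emph{equivalent} if each determines the other. The next lemma is proved in the Appendix.

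\begin{lem}\label{lem:flat}
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Given countably many variables, there is a refinement in which all finite tuples of them are flat. The probabilities of the events used can be made larger than any prescribed sequence that tends to $0$.
\item Suppose that $Z$ and $(X_i,Z)$, $i\ge1$, are flat. Conditionally on a suitable value of $Z$, every $X_i$ is flat with entropy $h(X_i\mid Z)$.
\item Suppose that $Z$ and $(X,Z)$ are flat, and let $X^*$ be a conditionally independent copy of $X$ given $Z$. Then $h(X^*\mid X,Z)=h(X^*\mid Z)$ in any refinement in which $(X,X^*,Z)$ is flat.
\end{enumerate}
\end{lem}

Whenever we write an entropy, we assume that (a) has been applied. In the same way we assume that any random number under discussion that lies between two fixed powers of $r$ has the form $r^{v+o(1)}$ with $v$ constant. Real parameters are handled through rational values and continuity. By (b), every inequality between entropies has a conditional version.

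\subsection{Branching functions and planks}
Let $t$ be a random point of $[0,1)$. Let $[t]_\tau$ be the left endpoint of the dyadic interval of length $r^\tau$ that contains $t$. For a variable $Y$, put
\[
S_Y(\tau)=h([t]_\tau\mid Y).
\]
This function is nondecreasing and $1$-Lipschitz, and $S_Y(0)=0$. Its increments are the entropies $h([t]_{\tau'}\mid[t]_\tau,Y)$. Therefore
\begin{equation}\label{eq:mono}
S_Y'\le S_Z'\ \text{ a.e.\ on }(\sigma,\infty)\quad\text{if }(Y,[t]_\sigma)\text{ determines }Z.
\end{equation}

\begin{defn}[Cinematic family]\label{def:cin}
A set $\cF\subseteq C^{k+1}[0,1]$ is cinematic of order $k$, with constant $A$, if it has diameter at most $A$ and
\[
\|f-g\|_{C^{k+1}}\le A\max_{0\le i\le k}|(f-g)^{(i)}(x)|\qquad\text{for all }f,g\in\cF,\ x\in[0,1].
\]
\end{defn}

For a variable $f$ whose values are functions, define the \emph{plank}
\[
P^k_f(\tau,\beta)=\Big([t]_\tau,\ \big(\lfloor r^{i\tau-\beta}f^{(i)}([t]_\tau)\rfloor\big)_{0\le i\le k}\Big).
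\]
Suppose that $f$ ranges over a cinematic family of order $k$, or else that $\|f\|_{C^{k+1}}\lessapprox1$ and $\beta\le(k+1)\tau$. By Taylor's formula, any two functions $f_1,f_2$ that give the same plank satisfy
\begin{equation}\label{eq:plank}
|(f_1-f_2)^{(i)}|\lessapprox r^{\beta-i\tau}\quad\text{on }\big[[t]_\tau,[t]_\tau+r^\tau\big],\qquad0\le i\le k+1.
\end{equation}
So the plank records the graph of $f$ over an interval of length $r^\tau$, with error $r^\beta$. We use \eqref{eq:plank} without comment to check that one plank determines another.

\section{Counting tangencies}

\subsection{The entropy inequality}
The following theorem is the main tool of the article.

\begin{thm}\label{thm:entropy}
Let $d\ge1$. Let $f,g$ be variables whose values are functions of $C^{d+1}$ norm $\lessapprox1$, and let $t$ be a random point. Suppose that $u=f-g$ satisfies
\begin{equation}\label{eq:tangent}
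|u^{(i)}(t)|\lessapprox r^{d-i}\quad(0\le i<d),\qquad|u^{(d)}(t)|\gtrapprox1.
\end{equation}
Then
\[
h\big(P^d_f(1,d)\big)\ge Q_d\int_0^1\min(S_f',S_g').
\]
\end{thm}

For $d=0$ the conclusion holds with no hypothesis, since the plank determines $[t]_1$.

\begin{proof}[Proof of Theorem \ref{thm:rect} assuming Theorem \ref{thm:entropy}]
Suppose that the bound fails for some $\eps$ along a sequence with $\eta\to0$. Put $r=\delta^{1/d}$. We have $\#\cR\le\delta^{-O(1)}$, and hence $\#\cF\le\delta^{-O(1)}\mu$. If $\mu>\delta^{-2}$, keep each function independently with probability $\delta^{-2}/\mu$. By Chernoff's bound this changes $\#\cF/\mu$ by a bounded factor and preserves \eqref{eq:broad} with the proportion $O(\eta)$ on the right. So we may assume that $\#\cF\le\delta^{-O(1)}$.

Choose $R\in\cR$ uniformly and then $f\in\cF(R)$ uniformly, and put $t=t_R$. Taylor's formula gives $|(f-p)^{(i)}(t)|\lesssim r^{d-i}$ for $i\le d$, where $p$ is the polynomial of $R$. As the rectangles are essentially distinct, $R$ is equivalent to $P^d_f(1,d)$. Make $f$, $R$ and the $[t]_\tau$ jointly flat, using events of probability at least $\eta^{1/2}$.

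Let $g$ be a conditionally independent copy of $f$ given $R$, so that $S_g=S_f$. By \eqref{eq:broad}, the event $|(f-g)^{(d)}(t)|\le\delta^\eta$ has probability $O(\eta^{1/2})$. After removing it, we have \eqref{eq:tangent}. Hence
\[
h(R)\ge Q_dS_f(1)=Q_d\big(h(R,f)-h(f)\big).
\]
Each value of $(R,f)$ has probability $\lessapprox(\mu\#\cR)^{-1}$. Thus $\#\cR\gtrapprox(\mu\#\cR/\#\cF)^{Q_d}$, that is, $\#\cR\lessapprox(\#\cF/\mu)^{Q_d/(Q_d-1)}$. This is a contradiction.

For sharpness, let $K=\delta^{-1/d}$ be a large integer and $k=\lceil1/\eta\rceil$. Take an integer $0\le x_0<K$ and a polynomial $q(x)=\sum_{i<d}q_ix^i$ with integers $|q_i|\le K^{d-i}$. The $k$ functions
\[
t\mapsto\frac\delta k\big(q(Kt)+j(Kt-x_0)^d\big),\qquad1\le j\le k,
\]
are tangent to one rectangle and satisfy \eqref{eq:broad}. This gives $\gtrsim_kK^{Q_d}$ essentially distinct rectangles. The polynomials $q(x)+j(x-x_0)^d$ have integer coefficients of size $O_k(K^{d-i})$, so only $O_k(K^{Q_d-1})$ functions occur.
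\end{proof}

We prove Theorem \ref{thm:entropy} by induction on $d$. The next two lemmas, for a given $k$, use it only for $d\le k$.

\subsection{Tangencies whose order varies with the scale}
Let $f,g$ be variables with values in a cinematic family of order $k$ with constant $O(1)$, and let $\beta\ge0$. Define $v_i\in[0,\beta]$ and the \emph{Newton function} $N$ by
\[
\max\big(|(f-g)^{(i)}(t)|,r^\beta\big)=r^{v_i+o(1)},\qquad N(\tau)=\min_{0\le i\le k}(v_i+i\tau).
\]
It is concave, with slopes in $\{0,\dots,k\}$. Since $\|f-g\|_{C^{k+1}}\lessapprox r^{N(0)}$, Taylor's formula gives
\begin{equation}\label{eq:newton}
|(f-g)^{(i)}(x)|\lessapprox r^{N(\tau)-i\tau}\qquad\text{for }|x-t|\le r^\tau,\ 0\le i\le k+1.
\end{equation}
In particular, $P_f^k(\tau,N(\tau))$ and $P_g^k(\tau,N(\tau))$ are equivalent.

\begin{lem}\label{lem:newton}
Suppose that $Z$ determines $[t]_{\tau_1}$ and that $h(g\mid f,Z)=h(g\mid Z)$. Then for $0\le\sigma\le\tau_1$,
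\[
h(Z)\ge h\big(P_f^k(\sigma,N(\sigma))\big)+\int_\sigma^{\tau_1}Q_{N'}\min(S_f',S_g').
\]
\end{lem}

\begin{proof}
Choose $\sigma=\sigma_0<\dots<\sigma_n=\tau_1$ so that $N$ is affine on each $[\sigma_l,\sigma_{l+1}]$. Put $Y_l=P_f^k(\sigma_l,N(\sigma_l))$ and $Y=(Y_0,\dots,Y_n)$. Both $(f,Z)$ and $(g,Z)$ determine $Y$, so
\[
h(Y\mid Z)=h(g\mid Z)-h(g\mid Y,Z)\le h(g\mid Z)-h(g\mid f,Z)=0.
\]
Thus $h(Z)\ge h(Y)$. By the chain rule it suffices to show that
\begin{equation}\label{eq:segment}
h(Y_{l+1}\mid Y_0,\dots,Y_l)\ge Q_j\int_{\sigma_l}^{\sigma_{l+1}}\min(S_f',S_g'),
\end{equation}
where $j$ is the slope of $N$ on this interval.

Condition on $Y_0,\dots,Y_l$. By \eqref{eq:mono}, this does not change $S_f'$ or $S_g'$ beyond $\sigma_l$. Fix one value $f_0$ of $f$, and apply to $f$ and $g$ the map
\[
\phi\mapsto r^{-N(\sigma_l)}(\phi-f_0)([t]_{\sigma_l}+r^{\sigma_l}\,\cdot\,).
\]
By \eqref{eq:plank} and \eqref{eq:newton}, the new functions have $C^{k+1}$ norm $\lessapprox1$. If $j\ge1$, they satisfy \eqref{eq:tangent} with $d=j$ and with $r^{\sigma_{l+1}-\sigma_l}$ in place of $r$. Indeed, $v_i+i\sigma_{l+1}\ge N(\sigma_l)+j(\sigma_{l+1}-\sigma_l)$ for all $i$, while $v_j+j\sigma_l=N(\sigma_l)$ and $v_j<\beta$. The plank in the conclusion of Theorem \ref{thm:entropy} is determined by $Y_{l+1}$, so \eqref{eq:segment} follows. The case $j=0$ is trivial.
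\end{proof}

\subsection{An estimate of Kaufman type}
The next lemma is an entropy form of a case of Zahl's bound for Furstenberg sets of curves \cite{Z}.

\begin{lem}\label{lem:kaufman}
Let $p$ be a variable whose values are polynomials of degree at most $k$ with coefficients $O(1)$. Suppose that
\[
h\big(P^k_p(0,\sigma)\big)\ge s\sigma-\eta\quad\text{and}\quad S_p(\sigma)\ge s\sigma-\eta\qquad\text{for }0\le\sigma\le1.
\]
Then $h(P^0_p(1,1))\ge2s-(k+2)\eta$.
\end{lem}

\begin{proof}
Replace $t$ by $[t]_1$. Let $Z=P^0_p(1,1)$, and let $p^*$ be a conditionally independent copy of $p$ given $Z$. The Newton function of $p,p^*$ with $\beta=1$ has $N(1)=1$. Since $Q_j\ge1+j$, Lemma \ref{lem:newton} gives
\[
h(Z)\ge sN(0)-\eta+\int_0^1(1+N')S_p'.
\]
The function $1+N'$ is a sum of at most $k+1$ indicators of intervals $[0,\sigma]$. So the integral is at least $s\int_0^1(1+N')-(k+1)\eta=s(2-N(0))-(k+1)\eta$.
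\end{proof}

\subsection{Proof of Theorem \ref{thm:entropy}}
Assume the theorem for all orders below $d$. Put $s=\min(S_f',S_g')$ and
\[
R(\tau)=P_f^d(\tau,d\tau),\qquad R^\flat(\tau)=P_{f'}^{d-1}(\tau,(d-1)\tau),\qquad0\le\tau\le1.
\]
In both families a later member determines the earlier ones, and $R(\tau)$ determines $R^\flat(\tau)$. By \eqref{eq:tangent}, replacing $f$ by $g$ gives equivalent variables.

Let $e$ be a small power of $2$, and let $c\in e\Z$. By the chain rule, $h(R(c+e)\mid R(c))=U_c+V_c$, where
\[
U_c=h\big(R^\flat(c+e)\mid R(c)\big),\qquad V_c=h\big(R(c+e)\mid R(c),R^\flat(c+e)\big).
\]
We bound $U_c$ by induction and $V_c$ by Lemma \ref{lem:kaufman}. The second bound loses the entropy of $t$ given a coarse description of the curve. The first bound gains at least as much.

\subsubsection{Refining the derivatives}
Let $de\le c\le1-e$. For a dyadic $e'\le e$ and $x\in e'\Z\cap[c,c+e)$, put
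\[
F_f(x,e')=P^{d-1}_{f'}\big(x,(d-1)(x+e')\big).
\]
On $(x,x+e')$ define $D^f_{e,e'}=S'_Y$, where $Y=(R(c),F_f(x,e'))$. Define $F_g$ and $D^g_{e,e'}$ in the same way.

Condition on $R(c)$ and $R^\flat(x)$. Replace $f'$ and $g'$ by the polynomials whose Taylor coefficients are the rounded ones recorded in $F_f$ and $F_g$. Subtract one fixed such polynomial, rescale the interval of length $r^x$ to $[0,1]$, and divide by $r^{(d-1)x}$. Since $x\ge(d-1)e'$, the replacement changes the rescaled functions by $\lessapprox r^{(d-1)e'}$ in $C^{d-1}$. So the theorem of order $d-1$ applies to them, with $r^{e'}$ in place of $r$. It gives
\[
h\big(R^\flat(x+e')\mid R(c),R^\flat(x)\big)\ge Q_{d-1}\int_x^{x+e'}\min(D^f_{e,e'},D^g_{e,e'}).
\]

For $x'\in\{x,x+e'/2\}$, the pair $(F_f(x,e'),[t]_{x'})$ determines $F_f(x',e'/2)$. By \eqref{eq:mono}, $D^f_{e,e'}$ therefore increases a.e.\ to a limit $D^f_e$ as $e'\to0$. Summing over $x$ and passing to the limit, we get
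\begin{equation}\label{eq:U}
U_c\ge Q_{d-1}\int_c^{c+e}\min(D_e^f,D_e^g).
\end{equation}
When $e$ is halved, the variable $R(c)$ in the definition can only become finer. So $D_e^f$ decreases a.e.\ to a limit $D^f$ as $e\to0$. By \eqref{eq:mono} once more, $S_f'\le D^f\le1$. The same holds for $g$.

\subsubsection{Refining the height}
Let $2d^2e\le c\le1-d^2e$. Put $c_-=c-(d-1)e$ and $c_+=c+(d-1)^2e$. Then $d^2e\le c_-\le1-d^2e$, and
\[
c+e=c_-+de,\qquad dc=c_++(d-1)c_-,\qquad c_++de=c_-+d^2e.
\]
Let $I$ be the dyadic interval of length $r^{c_-}$ that contains $t$, and put
\[
C_\sigma=P^d_f(c_-,dc+\sigma),\qquad0\le\sigma\le de.
\]
Let $\kappa$ record $f^{(d)}(t)$ and $g^{(d)}(t)$ with error $r^{d^2e}$. This variable does not depend on $c$, and $h(\kappa)\le2d^2e$.

By \eqref{eq:tangent} and Taylor's formula, for $x\in I$ and $0\le i\le d$,
\begin{equation}\label{eq:model}
\Big|f^{(i)}(x)-g^{(i)}(x)-u^{(d)}(t)\frac{(x-t)^{d-i}}{(d-i)!}\Big|\lessapprox r^{d(c+e)-ic_-}.
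\end{equation}
The triple $(g,\kappa,[t]_{c_-})$ gives $u^{(d)}(t)$ with error $\lessapprox r^{d^2e}$, and an error of this size does not affect \eqref{eq:model}. Changing $t$ by $r^{c_+}$ changes the third term by $\lessapprox r^{dc-ic_-}$. So $(g,\kappa,[t]_{c_+})$ determines $C_0$. Taking $i=d-1$ and using $|u^{(d)}(t)|\gtrapprox1$, we also see that $(g,\kappa,C_\sigma)$ determines $[t]_{c_++\sigma}$. Hence
\begin{equation}\label{eq:K1}
h(C_\sigma\mid C_0,\kappa)\ge h(C_\sigma\mid g,\kappa,[t]_{c_+})\ge\int_{c_+}^{c_++\sigma}S'_{(g,\kappa)}.
\end{equation}
Also,
\begin{equation}\label{eq:K2}
h([t]_{c_-+\sigma}\mid f,C_0,\kappa)=\int_{c_-}^{c_-+\sigma}S'_{(f,\kappa)}.
\end{equation}
Let $s_c$ be the average of $s$ over $[c,c+e]$. Both integrals are at least $s_c\sigma-\eta_c$, where
\[
\eta_c=\int_{c_-}^{c_-+d^2e}\Big(|s-s_c|+\big(S_f'-S'_{(f,\kappa)}\big)+\big(S_g'-S'_{(g,\kappa)}\big)\Big).
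\]
The last two terms are nonnegative, and each has integral at most $h(\kappa)$ over $[0,1]$. With the continuity of translation in $L^1$, this shows that $\sum_c\eta_c\to0$ as $e\to0$.

Now condition on $(C_0,\kappa)$ and fix one value $f_0$ of $f$. The function $r^{-dc}(f-f_0)([t]_{c_-}+r^{c_-}\,\cdot\,)$ has $d$th derivative $\lessapprox r^{de}$. So it is within $\lessapprox r^{de}$ of its Taylor polynomial $p$ of degree $d-1$ at $0$, whose coefficients are $O(1)$. Knowing these coefficients with error $r^\sigma$ is equivalent to knowing $C_\sigma$. By \eqref{eq:K1} and \eqref{eq:K2}, Lemma \ref{lem:kaufman} applies to $p$, with $k=d-1$ and with $r^{de}$ in place of $r$. The plank in its conclusion is determined by $R(c+e)$. Thus
\begin{equation}\label{eq:K3}
h\big(R(c+e)\mid C_0,\kappa\big)\ge2de\,s_c-(d+1)\eta_c.
\end{equation}

For $c'\in e\Z\cap[c_-,c]$, the pair $(C_0,[t]_{c'})$ determines $R(c')$ and $F_f(c',e)$. This is because $dc'\le dc$ and $(d-1)(c'+e)\le dc-c_-$. Two things follow. First, $(C_0,[t]_{c+e})$ determines $R(c)$ and $R^\flat(c+e)$, so
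\[
V_c\ge h\big(R(c+e)\mid C_0,\kappa\big)-h([t]_{c+e}\mid C_0).
\]
Second, by \eqref{eq:mono},
\[
h([t]_{c+e}\mid C_0)\le\int_{c_-}^{c+e}D^f_{e,e}\le\int_{c_-}^{c+e}D^f_e.
\]
We combine these with \eqref{eq:K3}, and repeat the argument with $f$ and $g$ interchanged. This gives
\begin{equation}\label{eq:V}
V_c\ge2de\,s_c-(d+1)\eta_c-\min\Big(\int_{c_-}^{c+e}D_e^f,\ \int_{c_-}^{c+e}D_e^g\Big).
\end{equation}

\subsubsection{Summation}
Sum \eqref{eq:U} and \eqref{eq:V} over $c$, and let $e\to0$. The averages of $D^f_e$ and $D_e^g$ over the intervals $[c_-,c+e]$, viewed as step functions of $c$, converge in $L^1$ to $D^f$ and $D^g$. Therefore
\[
h(R(1))\ge(Q_{d-1}-d)\int_0^1\min(D^f,D^g)+2d\int_0^1s.
\]
We have $Q_{d-1}\ge d$ and $\min(D^f,D^g)\ge s$. So the right side is at least $(Q_{d-1}+d)\int_0^1s=Q_d\int_0^1s$. This proves Theorem \ref{thm:entropy}. \qed

\section{Anti-compression}

\subsection{Preliminary reductions}
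In this section $\cF$ is a finite cinematic family of order $d$, the norm is that of $C^{d+1}$, and $q=1+1/d$. Let $\nu$ be a measure with support $\cF$, and put
\[
m=\delta^{-1}\sum_{f\in\cF}\nu(f)\mathbf 1_{f^\delta}.
\]
For each $f$, let $H_f\in2^{\Z}$ be a number such that
\begin{equation}\label{eq:frostman}
\nu\{g:\|g-f\|\le\rho\}\le H_f\,\rho\qquad\text{for all }\rho\ge\delta.
\end{equation}
For $\cG\subseteq\cF$ write $\cE(\cG)=\sum_{f\in\cG}H_f^{1/d}\nu(f)$.

\begin{thm}\label{thm:dual}
We have $\int m^q\lesssim|\log\delta|\,\cE(\cF)$.
\end{thm}

\begin{proof}[Proof of anti-compression in Theorems \ref{thm:area} and \ref{thm:max} assuming Theorem \ref{thm:dual}]
Divide $[1,2]\times B$ into finitely many small pieces. By Definition \ref{def:family}(a), the functions $\gamma_{a,b}$ from one piece form a cinematic family of order $d$, and $\|\gamma_{a,b}-\gamma_{a',b'}\|\gtrsim|a-a'|$. It suffices to treat one piece.

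For the $i$th interval of length $\delta$ in $[1,2]$, choose a curve $f_i$, with $a$ in that interval, whose average of $|F|$ is at least half the supremum. Given $c_i\ge0$, put $\nu(f_i)=\delta c_i$. We can take $H_{f_i}$ comparable to the discrete Hardy--Littlewood maximal function of $(c_i)$, so that $\cE(\cF)\lesssim\delta\sum c_i^q$. Theorem \ref{thm:dual} gives $\|\sum c_i\mathbf 1_{f_i^\delta}\|_q^q\lesssim|\log\delta|\,\delta\sum c_i^q$. By duality,
\[
\|M_\delta F\|_{d+1}\lesssim|\log\delta|^{d/(d+1)}\|F\|_{d+1}.
\]
Interpolation with $L^\infty$ and H\"older's inequality give the upper bound in Theorem \ref{thm:max}. Taking $F=\mathbf 1_{E(\delta)}$ gives the lower bound in Theorem \ref{thm:area}.
\end{proof}

The logarithm in Theorem \ref{thm:dual} counts the dyadic distances between two curves. At each distance we need an estimate with no loss. For its statement, suppose that $\delta$ is small, that $\nu(\cF)\le6$, and that every $H_f$ equals $1$ or $H$, where $H\ge1$.

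\begin{defn}[Contact]
A contact is a triple $\omega=(f,g,J)$, where $H_f=H$, $H_g=1$, $\|f-g\|\ge1$, and $J$ is a component of $\{|f-g|\le4\delta\}$. It comes with one point $(x_\omega,y_\omega)\in f^\delta\cap g^\delta$, $x_\omega\in J$, and one dyadic number $\theta_\omega\le1$ such that
\begin{equation}\label{eq:density}
\nu\{\phi:|\phi(x_\omega)-y_\omega|\le\rho\}\le2^d\theta_\omega^{-d}\rho\qquad\text{for all }\rho\ge\delta.
\end{equation}
For a set $\Omega$ of contacts, put
\[
L_\omega=\theta_\omega^{d-1}|J|/\delta,\qquad W(\Omega)=\sum_{\omega\in\Omega}\nu(f)\nu(g)L_\omega.
\]
\end{defn}

\begin{prop}\label{prop:contact}
There is $c=c(d,A)>0$ such that $W(\Omega)\lesssim H^{-c}\cE(\cF)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:dual} assuming Proposition \ref{prop:contact}]
Let
\[
m^*(x,y)=\sup_{\rho\ge\delta}\rho^{-1}\nu\{\phi:|\phi(x)-y|\le\rho\}.
\]
Then $m\le m^*$, and $\|m^*\|_q\lesssim\|m\|_q$ by the maximal theorem in $y$. H\"older's inequality now gives
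\[
\int m^q\lesssim\int m^2(m^*)^{q-2}=\delta^{-2}\sum_{f,g}\nu(f)\nu(g)\int_{f^\delta\cap g^\delta}(m^*)^{q-2}.
\]
The points where $m^*\le H_f$ contribute $O(\cE(\cF))$, as we see by summing in $g$ first. By symmetry, we may restrict each integral to $\{m^*>\max(H_f,H_g)\}$. For any fixed large $C$, the pairs with $\|f-g\|\le C\delta$ then contribute $O(\cE(\cF))$ by \eqref{eq:frostman}.

Consider the pairs with $\rho\le\|f-g\|<2\rho$, for one of the $O(|\log\delta|)$ remaining dyadic $\rho$. The map $f\mapsto(f^{(i)}(0))_{i\le d}$ is bi-Lipschitz on $\cF$. So there are boundedly overlapping balls of radius $3\rho$ such that each of these pairs lies in one ball.

Fix a ball, with centre $f_0$, and fix the values $H_f=H_1\ge H_g=H_2$. Keep only the curves of the ball with these two values. Replace each $\phi$ by $(\phi-f_0)/\rho$, replace $\delta$ by $\delta/\rho$, and replace $\nu$ by $\nu/(\rho H_2)$. We are now in the setting of the proposition, with $H=H_1/H_2$. Over each $J$, choose $(x_\omega,y_\omega)$ in the domain of integration so that $m^*$ is within a factor $2$ of its infimum, and choose $\theta_\omega$ with $\theta_\omega^{-d}\le m^*/H_2<2^d\theta_\omega^{-d}$ there. After undoing the scaling, the proposition bounds the contribution of these pairs by $O((H_2/H_1)^c)$ times $\cE$ of the curves that we kept. Summing over $H_1$, $H_2$ and the balls gives $O(\cE(\cF))$ for each $\rho$.
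\end{proof}

\subsection{Localisation}
We now reduce Proposition \ref{prop:contact} to a situation in which all the relevant scales are powers of one large parameter.

Let $\omega$ be a contact and $u=f-g$. On a subinterval of $J$ of length $\ell=\min(|J|,\delta^{1/(d+1)})$, Taylor's formula gives $|u^{(i)}|\lesssim\delta\ell^{-i}$ for $i\le d$. As $\|u\|\ge1$, Definition \ref{def:cin} forces $\ell\lesssim\delta^{1/d}$. Hence $\ell=|J|$ and
\begin{equation}\label{eq:J}
|J|\lesssim\delta^{1/d},\qquad|u^{(i)}(x_\omega)|\lesssim\delta|J|^{-i}\quad(0\le i\le d).
\end{equation}
On an interval of small fixed length that meets $\{|u|\le4\delta\}$, one of $u',\dots,u^{(d)}$ has no zero. By Rolle's theorem, each pair $f,g$ has $O(1)$ contacts.

It follows that the contacts with $L_\omega\lesssim H^{1/(2d)}$ contribute $O(H^{-1/(2d)}\cE(\cF))$. If $d=1$, these are all the contacts. So we assume from now on that
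\begin{equation}\label{eq:Llarge}
d\ge2,\qquad L_\omega\ge H^{1/(2d)}.
\end{equation}
Then \eqref{eq:J} gives $\theta_\omega\gtrsim\delta^{1/d}$. We may also assume that all $x_\omega$ lie in one closed interval $I_0$ of length $1/(2A)$. For a difference $w$ of two members of $\cF$ and $x\in I_0$, Definition \ref{def:cin} shows that
\begin{equation}\label{eq:top}
\max_{i<d}|w^{(i)}(x)|<\|w\|/A\quad\Longrightarrow\quad|w^{(d)}|\ge\|w\|/(2A)\ \text{ on }I_0.
\end{equation}

A set of curves is \emph{$\ell$-tangent at $x$} if every difference $w$ of two of its members satisfies $|w^{(i)}(x)|\le\ell^{d-i}$ for $i<d$. A contact $\omega$ is \emph{$\Lambda$-tame} if $L_\omega\le\Lambda$, $H\le\Lambda$, and both of its curves lie in a set $\cB_\omega$ such that
\[
\nu(\cB_\omega)\ge\Lambda^{-1}\quad\text{and}\quad\cB_\omega\text{ is $\Lambda\theta_\omega$-tangent at }x_\omega.
\]
Every contact is $\Lambda$-tame for large $\Lambda$. Let $\Omega_\Lambda$ consist of those for which $\Lambda$ is the least such power of $2$. Since $\Lambda\ge H$, it suffices to prove
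\begin{equation}\label{eq:goal}
W(\Omega_\Lambda)\lesssim\Lambda^{-c}\cE(\cF).
\end{equation}
As $W(\Omega_\Lambda)\lesssim\Lambda\nu(\cF)^2$, we may assume that $\Lambda$ is large. We fix $\Lambda$, and a set $\cB_\omega$ for each $\omega\in\Omega_\Lambda$.

\subsubsection{Exceptional curves}
Call $\phi$ \emph{exceptional} if it lies in $\cB_{\omega_1}\cap\cB_{\omega_2}$ for two contacts with
\[
|x_{\omega_1}-x_{\omega_2}|\ge\Lambda^{10}\max(\theta_{\omega_1},\theta_{\omega_2}).
\]
We claim that the exceptional curves have measure $O(\Lambda^{-2})$. If there are any, then $\delta\lesssim\Lambda^{-10}$, so \eqref{eq:frostman} applies at the radii below.

Let $\phi$ be exceptional. By \eqref{eq:frostman}, the pairs $g_j,\tilde g_j\in\cB_{\omega_j}$ with $\|g_j-\tilde g_j\|\ge\Lambda^{-2}/2$ have product measure at least $\Lambda^{-2}/2$. For such a pair, \eqref{eq:top} shows that $|(g_j-\tilde g_j)^{(d-1)}|$ has a unique minimum point $z_j$ on $I_0$, and that $|z_j-x_{\omega_j}|\lesssim\Lambda^3\theta_{\omega_j}$. Therefore
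\[
|(\phi-g_j)^{(i)}(z_j)|\lesssim\Lambda^{-7}|z_1-z_2|\qquad(i<d,\ j=1,2).
\]
The distinct points $z_1,z_2$ depend only on the quadruple $(g_1,\tilde g_1,g_2,\tilde g_2)$. Fix the quadruple. By \eqref{eq:top} and the mean value theorem, the curves $\phi$ that satisfy these inequalities form a set of diameter $O(\Lambda^{-7})$, and hence of measure $O(\Lambda^{-6})$. The claim follows by Fubini's theorem.

The contacts that involve an exceptional curve thus contribute $O(\Lambda^{-1}\cE(\cF))$. We discard them, and we remove the exceptional curves from every $\cB_\omega$. We still have $\nu(\cB_\omega)\ge1/(2\Lambda)$.

\subsubsection{Classes and cores}
Let $K=50d$. At the cost of a factor $O(\log\Lambda)$, we may assume that all $\theta_\omega$ belong to one sequence $\theta_k=\Lambda^{-Kk}\theta_0$, $k\ge0$.

Consider the sets $\cB_\omega$ with $\theta_\omega\le\theta_k$, and join two of them if they intersect. The union of a connected component is a \emph{class of level $k$}. In a shortest chain between two such sets, nonconsecutive members are disjoint, so the chain has length $O(\Lambda)$. For consecutive members, the points $x_\omega$ are within $\Lambda^{10}\theta_k$ of each other. So all the points $x_\omega$ of a class lie in an interval of length $O(\Lambda^{11}\theta_k)$. Adding differences along a chain, we see that the class is $\Lambda^{13}\theta_k$-tangent at each of these points.

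Each class of level $k+1$ lies in a class of level $k$. The \emph{core} of a class $\cG$ of level $k$ is the class of level $k+1$ inside it that has measure greater than $\nu(\cG)/2$; it is empty if there is none. Let $\cG^\circ$ be $\cG$ with its core removed. (This is the heavy path decomposition of \cite{ST}.) When a curve lies in $\cG^\circ$, either it has no class at the next level or the measure of its class halves. So each curve lies in $\cG^\circ$ at $O(\log\Lambda)$ levels, and
\[
\sum_{k,\cG}\cE(\cG^\circ)\lesssim\cE(\cF)\log\Lambda.
\]
Let $\Omega_\cG$ be the set of remaining contacts that have $\theta_\omega=\theta_k$ and whose curves lie in $\cG$. The estimate \eqref{eq:goal}, and with it Proposition \ref{prop:contact}, now follows from the next lemma.

\begin{lem}\label{lem:class}
There is $c>0$ such that $W(\Omega_\cG)\le\Lambda^{-c}\cE(\cG^\circ)$ for all large $\Lambda$.
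\end{lem}

\subsection{Proof of Lemma \ref{lem:class}}
Suppose that the lemma is false. Then there is a sequence of configurations with $r:=\Lambda^{-1}\to0$ and $W(\Omega_\cG)>r^{o(1)}\cE(\cG^\circ)$. We use the notation of \S\ref{sec:entropy}. We will find a contact in $\Omega_\cG$ that is $\Lambda/2$-tame, which is a contradiction.

\subsubsection{The core}
Suppose that the core is not empty. It is $\ell$-tangent at a point $x_0$ of the class, where $\ell=\Lambda^{13-K}\theta_k\gtrsim\delta^{1/d}$. Let $w$ be a difference of two of its members. By \eqref{eq:top}, either $\|w\|\lesssim\ell$, or $|w^{(d)}|\sim\|w\|$ on $I_0$. In both cases Taylor's formula gives, for $x\in I_0$ and $s=|x-x_0|$,
\begin{equation}\label{eq:core}
s|w'(x)|+s^d\|w\|\lesssim|w(x)|+\ell(\ell+s)^{d-1}.
\end{equation}

Suppose that both curves of some $\omega\in\Omega_\cG$ lie in the core. Then \eqref{eq:core} gives $|x_\omega-x_0|\lesssim\ell$, so $|u'|\lesssim\ell^{d-1}$ on $J$. Since $u$ varies by at least $2\delta$ on $J$, we get $L_\omega\gtrsim(\theta_k/\ell)^{d-1}$, which contradicts $L_\omega\le\Lambda$. So at most one curve of each contact is in the core. We keep a subset of $\Omega_\cG$ that carries a third of the weight and in which either no curve is in the core, or always the first one is, or always the second.

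\subsubsection{Rescaling and sampling}
If $\rho:=\Lambda^{13}\theta_k<1$, take an interval $[z,z+\rho]\subseteq[0,1]$ that contains all the points of the class. Fix $f_0\in\cG$, and replace each $\phi\in\cG$ by $\rho^{-d}(\phi-f_0)(z+\rho\,\cdot\,)$. Divide $\theta_k$, $|J|$ and $\ell$ by $\rho$, and divide $\delta$ by $\rho^d$. This map magnifies derivatives of order below $d$, preserves that of order $d$, and shrinks that of order $d+1$. Hence the new family is cinematic with constant $O(1)$, and distances shrink by at most a constant factor. So \eqref{eq:frostman} persists up to a constant. The numbers $L_\omega$, tameness, \eqref{eq:density}, \eqref{eq:J} and the bound for $w'$ in \eqref{eq:core} are invariant. We may therefore assume that $r^{13}\le\theta_k\le1$.

Choose a contact at random, with probability proportional to its weight, and put $t=x_\omega$. Let $\alpha=\delta/|J|=\theta_k^{d-1}/L_\omega$. After refining, we have
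\[
\theta_k=r^{\tau_0+o(1)},\qquad L_\omega=r^{-\lambda+o(1)},\qquad\max(|J|,\alpha)=r^{\tau_1+o(1)},
\]
with $\tau_0,\lambda,\tau_1\ge0$. Put
\begin{equation}\label{eq:beta}
\beta=\lambda+(d-1)\tau_0+\tau_1.
\end{equation}
Then $\alpha=r^{\beta-\tau_1+o(1)}$, $\beta\le26d$ and $r^\beta\gtrapprox\delta$. We claim that
\begin{equation}\label{eq:close}
|u^{(i)}(t)|\lessapprox r^{\beta-i\tau_1}\qquad(0\le i\le d).
\end{equation}
If $|J|\ge\alpha$, this is \eqref{eq:J}. Otherwise $\beta=2\tau_1$; then \eqref{eq:J} gives the cases $i\le1$, and the others are trivial. So the Newton function $N$ of $f,g$, with this $\beta$, satisfies $N(\tau_1)=\beta$. As $\|u\|\gtrsim1$, we also have $N(0)=0$, and thus $N(\tau)\le d\tau$.

To make $f$ and $g$ variables, partition $\cG$ into $r^{-O(1)}$ \emph{atoms} of diameter at most $r^K$. We keep apart the core and $\cG^\circ$, and also the two values of $H_\phi$. Replace each curve by a fixed member of its atom. This affects neither \eqref{eq:close} nor $N$. In both cases below, the probability that a random curve lies in a given atom is at most $r^{-O(1)}$ times the measure of that atom. So we may assume that the atom of $g$ has measure $r^{w_g+o(1)}$, and we put
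\[
\bar h(g\mid Y)=h(g\mid Y)-w_g.
\]
We do the same for $f$ when it is random. If, for every value of $Y$, the atoms that occur with it have total measure $\lessapprox r^{-s}$, then $\bar h(g\mid Y)\le s$. Conversely, for some value of $Y$ they have total measure $\gtrapprox r^{-\bar h(g\mid Y)}$. In particular $\bar h(g)\le0$.

Let $Z=P_f^d(\tau_1,\beta)$, which is equivalent to $P_g^d(\tau_1,\beta)$. All the curves that occur with one value of $Z$ pass within $\lessapprox r^\beta$ of one point $(x_\omega,y_\omega)$. By \eqref{eq:density},
\begin{equation}\label{eq:mu}
\mu_g:=\beta+\bar h(g\mid Z)\le d\tau_0,
\end{equation}
and likewise for $f$. We will prove that
\begin{equation}\label{eq:rigid}
\lambda=0,\qquad N(\tau_0)=d\tau_0,\qquad\bar h(g)=0,\qquad h\big(P_g^d(\tau_0,d\tau_0)\big)=0.
\end{equation}
This suffices. The first equation and \eqref{eq:Llarge} give $L_\omega\lessapprox1$ and $H\lessapprox1$. By the last two, some value of the plank $P_g^d(\tau_0,d\tau_0)$ occurs with atoms of total measure $\gtrapprox1$. Take a contact $\omega$ with this value. By the second equation, these atoms together with the two curves of $\omega$ form a set that is $r^{-o(1)}\theta_k$-tangent at $x_\omega$. So $\omega$ is $\Lambda/2$-tame.

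\subsubsection{Neither curve is in the core}
We have $\nu(\cG^\circ)\lessapprox W(\Omega_\cG)\lesssim\Lambda\nu(\cG^\circ)^2$. So we may write $W(\Omega_\cG)=r^{-w+o(1)}$ with $w$ finite. Write $H=r^{-\chi_f+o(1)}$ and $\chi_g=0$. The assumption $\cE(\cG^\circ)\lessapprox W(\Omega_\cG)$ gives $\bar h(f)\le w-\chi_f/d$. Each pair of atoms has probability $\lessapprox r^{w_f+w_g-\lambda+w}$. Therefore
\begin{align*}
w-\lambda\le h(f,g)-w_f-w_g&\le\bar h(f)+S_f(\tau_1)+\bar h(g\mid f,Z)\\
&\le w-\chi_f/d+S_f(\tau_1)+\bar h(g\mid Z).
\end{align*}
Put $\Delta_f=\tau_1-S_f(\tau_1)+\chi_f/d$. By \eqref{eq:beta}, we have shown that
\begin{equation}\label{eq:first}
\Delta_f\le\mu_g-(d-1)\tau_0,
\end{equation}
and that equality forces $h(g\mid f,Z)=h(g\mid Z)$.

Next, let $f^*$ be a conditionally independent copy of $f$ given $Z$. Let $N^*$ be the Newton function of $f,f^*$ at the point $[t]_{\tau_1}$, and let $j=(N^*)'$. Then $N^*(\tau_1)=\beta$. By \eqref{eq:frostman},
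\[
h\big(P_f^d(0,N^*(0))\big)\ge\bar h(f)+N^*(0)-\chi_f.
\]
By the chain rule,
\begin{equation}\label{eq:hZ}
h(Z)=\bar h(f)+S_f(\tau_1)+\beta-\mu_f.
\end{equation}
We insert these into Lemma \ref{lem:newton}, with $\sigma=0$, and obtain
\begin{equation}\label{eq:second}
\begin{aligned}
\mu_f&\le\chi_f+\int_0^{\tau_1}\big(j-(Q_j-1)S_f'\big)\\
&=d\Delta_f-\int_0^{\tau_1}\Big((d-j)(1-S_f')+\tbinom j2S_f'\Big).
\end{aligned}
\end{equation}

The relations \eqref{eq:first}--\eqref{eq:second} also hold with $f$ and $g$ interchanged. Together they give
\[
\mu_f+\mu_g\le d(\mu_f+\mu_g)-2d(d-1)\tau_0,
\]
so $\mu_f+\mu_g\ge2d\tau_0$. By \eqref{eq:mu}, equality holds throughout. Thus $\mu_f=\mu_g=d\tau_0$, $\Delta_f=\Delta_g=\tau_0$, and the last integrand in \eqref{eq:second} vanishes a.e. This means that $S_f'=0$ where $j=d$, and $S_f'=1$ where $j<d$. As $j$ is nonincreasing, $S_f'$ is the indicator of $(\tau_0-\chi_f/d,\tau_1)$ on $(0,\tau_1)$. In the same way, $\tau_0\le\tau_1$ and $S_g'$ is the indicator of $(\tau_0,\tau_1)$.

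We can now apply Lemma \ref{lem:newton} to $f$ and $g$ themselves, with $\sigma=\tau_0$. Using \eqref{eq:hZ} for $g$, and $\beta=N(\tau_0)+\int_{\tau_0}^{\tau_1}N'$, we find
\[
\bar h(g)\ge h\big(P_g^d(\tau_0,N(\tau_0))\big)+\big(d\tau_0-N(\tau_0)\big)+\int_{\tau_0}^{\tau_1}\binom{N'}2.
\]
The left side is at most $0$, and the three terms on the right are nonnegative. So all four vanish. In particular $N'\le1$ on $(\tau_0,\tau_1)$, whence $\beta\le d\tau_0+\tau_1-\tau_0$. By \eqref{eq:beta}, $\lambda=0$. This proves \eqref{eq:rigid}.

\subsubsection{One curve is in the core}
The argument does not use the values $H_f,H_g$, so we name the curves such that $g$ is in the core. Since $W(\Omega_\cG)\gtrapprox\nu(\cG^\circ)$, there is one curve $f\in\cG^\circ$ whose contacts satisfy $\sum\nu(g)L_\omega\gtrapprox1$. We carry out the sampling above among these contacts only. Then $f$ is constant, $Z$ is equivalent to $[t]_{\tau_1}$, and $\bar h(g)\ge-\lambda$.

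Let $S(\tau)=h([t]_\tau)$, and let $\tau_2$ be the largest $\tau\le\tau_1$ with $S(\tau)=0$. By \eqref{eq:mu} and \eqref{eq:beta},
\[
-\lambda\le\bar h(g)\le S(\tau_1)+\bar h(g\mid Z)\le\tau_1-\tau_2+d\tau_0-\beta=\tau_0-\tau_2-\lambda.
\]
So $\tau_2\le\tau_0$. We claim that
\begin{equation}\label{eq:claim}
N(\tau_2)\ge\beta-\tau_1+\tau_2.
\end{equation}
Since $N(\tau_2)\le d\tau_2$, the claim gives $\lambda\le(d-1)(\tau_2-\tau_0)$. Hence $\lambda=0$, $\tau_2=\tau_0$, $N(\tau_0)=d\tau_0$ and $\bar h(g)=0$. The plank $P^d_g(\tau_0,d\tau_0)$ is then determined by $[t]_{\tau_0}$, which has entropy $0$. So \eqref{eq:rigid} holds.

It remains to prove \eqref{eq:claim}. It is clear if $\tau_2=\tau_1$, so let $\tau_2<\tau_1$. After refining we have $|t-x_0|\gtrapprox r^{\tau_2}$, since otherwise $S$ would vanish beyond $\tau_2$. Take $\tau\in(\tau_2,\tau_1)$ with $S'(\tau)>0$, and any $\tau'>\tau$. As $S(\tau')>S(\tau)$, there are $d$ contacts whose points $x_1,\dots,x_d$ are $r^{\tau'}$-separated and lie in one interval of length $r^\tau$. Let $g_1,\dots,g_d$ be their curves in the core, and put $u=f-g_1$.

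By \eqref{eq:newton} and \eqref{eq:close}, $|(g_l-g_1)(x_l)|\lessapprox r^{N(\tau)}$. The last term in \eqref{eq:core} is $O(r^{K-13})=O(r^\beta)$, so $|(g_l-g_1)'(x_l)|\lessapprox r^{N(\tau)-\tau_2}$. Using \eqref{eq:close} again, we get
\[
|u'(x_l)|\lessapprox r^{N(\tau)-\tau_2}+r^{\beta-\tau_1}\qquad(1\le l\le d).
\]
On our interval, $u'$ is within $O(r^{d\tau})$ of its Taylor polynomial of degree $d-1$ at $x_1$. Lagrange interpolation bounds the coefficients of this polynomial, and yields
\[
N(\tau)\ge\min\big\{N(\tau)+\tau-\tau_2,\ \beta-\tau_1+\tau,\ (d+1)\tau\big\}-d(\tau'-\tau).
\]
Let $\tau'\to\tau$. The first and third entries are strictly larger than $N(\tau)$, so $N(\tau)\ge\beta-\tau_1+\tau$. We can take $\tau$ arbitrarily close to $\tau_2$, and \eqref{eq:claim} follows. This proves Lemma \ref{lem:class}. \qed

\section{Compression}
We construct the set in Theorem \ref{thm:area}. The method is that of Sawyer \cite{Saw} and of \cite{CY}, except that at each step we match $d$ Taylor coefficients instead of one.

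\begin{proof}[Proof of compression in Theorems \ref{thm:area} and \ref{thm:max}]
It suffices to treat $a\in[a_0,a_0+\ell]$ for a small constant $\ell$. Let $x_j$ be the distance from $\log_2j$ to $2\Z$. Then $|x_{j+1}-x_j|\le2/j$. If $M$ is a power of $2$, the points $x_M,\dots,x_{2M}$ run from one end of $[0,1]$ to the other.

Let $b_0$ be the centre of $B$. Given digits $\eps_j\in\{0,1\}$, put $a_j=a_{j-1}+\ell\eps_j2^{-j}$. Keep $\gamma,\dots,\partial_t^{d-1}\gamma$ fixed at $t=x_j$, and move $a$ from $a_{j-1}$ to $a_j$. By Definition \ref{def:family}(b), this moves $b$ from $b_{j-1}$ to a point $b_j$ with $|b_j-b_{j-1}|\lesssim\ell2^{-j}$. If $\ell$ is small, the path stays in $B$. The functions $\gamma_j=\gamma_{a_j,b_j}$ satisfy
\[
|\gamma_j(t)-\gamma_{j-1}(t)|\lesssim2^{-j}|t-x_j|^d.
\]
They converge to a member $\gamma_\infty$ of the family, which depends continuously on the digits. Let $E$ be the union of the graphs of all $\gamma_\infty$. It is compact, and every $a\in[a_0,a_0+\ell]$ occurs.

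Fix $t$ and a power $M$ of $2$, and choose $j\in[M,2M]$ with $|t-x_j|\le2/M$. Then
\[
|\gamma_\infty(t)-\gamma_j(t)|\lesssim\sum_{i>j}2^{-i}\Big(\frac{i-j+1}M\Big)^d\lesssim2^{-j}M^{-d}.
\]
There are at most $2^j$ functions $\gamma_j$. The curves are uniformly Lipschitz, so the slice of $E(\delta)$ over $t$ has length $O(M^{-d}+2^{2M}\delta)$. For small $\delta$, choose $M\sim|\log\delta|$ with $2^{2M}\le\delta^{-1/2}$. The part of $E(\delta)$ outside the strip $0\le t\le1$ has area $O(\delta)$. Hence $|E(\delta)|\lesssim|\log\delta|^{-d}$.

Finally, take the union of these sets over the finitely many intervals that make up $[1,2]$, and call it $E$ again. Then $M_\delta\mathbf 1_{E(\delta)}=1$ on $[1,2]$, which gives the lower bound in Theorem \ref{thm:max}.
\end{proof}

\section{Appendix}
\begin{proof}[Proof of Lemma \ref{lem:flat}]
(a) List the finite tuples as $X_1,X_2,\dots$, and let $p_i$ be the mass function of $X_i$. Outside an event of probability $o(1)$, the number $\log p_i(X_i)/\log r$ lies in a fixed bounded interval. Fix $k$. By the pigeonhole principle, there is an event of probability at least $c_k>0$ on which, for each $i\le k$, this number is within $1/k$ of a constant $h_i$. On this event $X_i$ takes at most $r^{-h_i-1/k}$ values, each of conditional probability at most $c_k^{-1}r^{h_i-1/k}$. Let $k\to\infty$ slowly enough, and pass to a subsequence along which each $h_i$ converges.

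(b) Fix $\eps>0$. The values of $Z$ that have probability less than $r^{h(Z)+\eps}$ have total probability $\lessapprox r^\eps$. By Markov's inequality, so do the values that occur with more than $r^{-h(X_i\mid Z)-\eps}$ values of $X_i$. Given any other value of $Z$, each value of $X_i$ has conditional probability $\lessapprox r^{h(X_i\mid Z)-\eps}$. Let $\eps\to0$ slowly, and include more and more indices $i$.

(c) Discard the values of $Z$ of probability less than $r^{h(Z)+\eps}$; they remain negligible in every refinement. Each remaining value of $(X,X^*,Z)$ has probability $\lessapprox r^{2h(X,Z)-h(Z)-\eps}$. Hence $h(X^*\mid X,Z)\ge h(X^*\mid Z)-\eps$ for every $\eps>0$. The reverse inequality always holds.
\end{proof}

\begin{thebibliography}{WWW99}
\bibitem[BR68]{BR} A.~S. Besicovitch and R.~Rado, \emph{A plane set of measure zero containing circumferences of every radius}, J. London Math. Soc. 43 (1968).
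\bibitem[CY26]{CY} X.~Chen and T.~Yang, \emph{Sharp volume bounds for BRK-type sets of surfaces of revolution}, arXiv:2609.39059.
\bibitem[CYZ25]{CYZ} X.~Chen, T.~Yang and Y.~Zhong, \emph{Improved packing of hypersurfaces in $\R^d$}, arXiv:2501.03532.
\bibitem[C\'or77]{Cor} A.~C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. 99 (1977).
\bibitem[Cut26]{Cut} \emph{Cutting circles and parabolas into fewer pseudosegments}, arXiv:2612.08300.
\bibitem[Gut15]{Guth} L.~Guth, \emph{A short proof of the multilinear Kakeya inequality}, Math. Proc. Cambridge Philos. Soc. 158 (2015).
\bibitem[HS12]{HS} M.~Hochman and P.~Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).
\bibitem[Hru13]{Hru} E.~Hrushovski, \emph{On pseudo-finite dimensions}, Notre Dame J. Form. Log. 54 (2013).
\bibitem[Kau68]{Kau} R.~Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika 15 (1968).
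\bibitem[Kei99]{Kei} U.~Keich, \emph{On $L^p$ bounds for Kakeya maximal functions and the Minkowski dimension in $\R^2$}, Bull. London Math. Soc. 31 (1999).
\bibitem[KS19]{KS} T.~Keleti and P.~Shmerkin, \emph{New bounds on the dimensions of planar distance sets}, Geom. Funct. Anal. 29 (2019).
\bibitem[Kin68]{Kin} J.~R. Kinney, \emph{A thin set of circles}, Amer. Math. Monthly 75 (1968).
\bibitem[KW99]{KW} L.~Kolasa and T.~Wolff, \emph{On some variants of the Kakeya problem}, Pacific J. Math. 190 (1999).
\bibitem[Lou26]{Lou} Y.~Lou, \emph{$p$-adic curved Kakeya sets, projection theorem and covering numbers}, arXiv:2609.22485.
\bibitem[MO25]{MO} D.~Maldague and A.~Ortiz, \emph{Tangency counting for well-spaced circles}, arXiv:2504.14118.
\bibitem[Nad26]{Nad} A.~Nadjimzadah, \emph{Lifting curved Kakeya sets to linear Kakeya sets}, arXiv:2609.06299.
\bibitem[Ope26]{OAI} OpenAI, \emph{Local smoothing for the Euclidean wave equation}, preprint, October 2026.
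\bibitem[PYZ22]{PYZ} M.~Pramanik, T.~Yang and J.~Zahl, \emph{A Furstenberg-type problem for circles, and a Kaufman-type restricted projection theorem in $\R^3$}, arXiv:2207.02259.
\bibitem[Saw87]{Saw} E.~Sawyer, \emph{Families of plane curves having translates in a set of measure zero}, Mathematika 34 (1987).
\bibitem[ST83]{ST} D.~D. Sleator and R.~E. Tarjan, \emph{A data structure for dynamic trees}, J. Comput. System Sci. 26 (1983).
\bibitem[Wan26]{Wang} X.~Wang, \emph{OpenAI's proof of the local smoothing conjecture: a harmonic analytic perspective}, arXiv:2611.30274.
\bibitem[Wol97]{W97} T.~Wolff, \emph{A Kakeya-type problem for circles}, Amer. J. Math. 119 (1997).
\bibitem[Wol00]{W00} T.~Wolff, \emph{Local smoothing type estimates on $L^p$ for large $p$}, Geom. Funct. Anal. 10 (2000).
\bibitem[YZ24]{YZ} T.~Yang and Y.~Zhong, \emph{Construction of a curved Kakeya set}, arXiv:2408.01917.
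\bibitem[Zah23]{Z} J.~Zahl, \emph{On maximal functions associated to families of curves in the plane}, arXiv:2307.05894.
\end{thebibliography}

\end{document}
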